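\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\osc}{osc}

\title{Existence, uniqueness and stability for the Vlasov-Poisson system beyond shell-crossing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Monokinetic (cold) solutions of the Vlasov-Poisson system typically develop caustics in finite time. At this moment, called shell-crossing, the spatial density blows up like a power, and the known uniqueness criteria cease to apply. We prove that in any dimension $d\geq2$, for both signs of the interaction and without symmetry, the solution continues beyond shell-crossing under an open transversality condition. The continuation is unique, and H\"older stable in Wasserstein distance, among the Lagrangian measure solutions that satisfy a time-averaged form of Miot's criterion. In particular, we construct Zel'dovich pancakes for the exact three-dimensional system. The proofs use the second-order structure of the characteristics: a particle crosses the sheets of matter around it with non-zero speed, so the force gradient can be controlled after integration in time.
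\end{abstract}

\section{Introduction}

This article is concerned with measure solutions of the Vlasov-Poisson system in dimension $d\geq2$,
\begin{equation}\label{eq:VP}
\begin{cases}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad (t,x,v)\in[0,T]\times\R^d\times\R^d,\\
E=K*\rho,\qquad K(x)=\gamma\,\dfrac{x}{|x|^d},\qquad \rho=\displaystyle\int_{\R^d} f\,dv,
\end{cases}
\end{equation}
where $\gamma=1$ for a plasma and $\gamma=-1$ for gravitating matter.

For $d=2,3$, smooth localized data have global classical solutions \cite{UO,Pf,LP}. For weaker solutions, the uniqueness theory rests on bounds for $\rho$. Loeper \cite{Lo} treated bounded densities, and Miot \cite{Mi} allowed
\begin{equation}\label{eq:miot}
\sup_{t\in[0,T]}\,\sup_{p\geq1}\,p^{-1}\|\rho(t)\|_{L^p}<\infty .
\end{equation}
Holding and Miot \cite{HM} proved stability estimates of Dobrushin type \cite{Do} in exponential Orlicz spaces, and these were extended to Yudovich spaces in \cite{CISS,JR}. All these criteria require $\rho\in L^p_{\rm loc}$ for every finite $p$. Uniqueness of weak solutions can fail in general \cite{NU}.

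\medskip

The unbounded densities that matter most in physics are much more singular than this. Cold dark matter and cold beams are described by data
\begin{equation}\label{eq:cold}
f_0(x,v)=\rho_0(x)\,\delta(v-u_0(x)).
\end{equation}
The solution lives on a $d$-dimensional sheet $\{(X(t,a),V(t,a))\}$ in phase space. While this sheet is a graph over $x$, system \eqref{eq:VP} is the pressureless Euler-Poisson system. Typically, $\det\nabla X$ vanishes in finite time. This is \emph{shell-crossing}. According to Zel'dovich \cite{Ze}, the sheet then folds and forms a thin three-stream region, the \emph{pancake}. It is bounded by caustics, near which $\rho$ behaves like the inverse square root of the distance, or worse \cite{ASZ}.

Beyond shell-crossing, the Cauchy problem has been studied mainly in dimension one. There, weak solutions with measure data exist globally \cite{ZM} and need not be unique \cite{MMZ}. In higher dimension, superpositions of smooth graphs are treated locally in time in \cite{BEH}, and the approach to shell-crossing of quasi-one-dimensional flows is studied in \cite{RF}. After shell-crossing there are formal expansions and simulations, for which we refer to the survey \cite{Ra}. The general existence theory of \cite{ACF} requires $f_0\in L^1$. To our knowledge, for $d\geq2$ and without symmetry, neither existence nor uniqueness was known beyond the first caustic.

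\medskip

We prove both under a transversality condition, which allows the shell-crossing described by Zel'dovich. Theorem \ref{thm:exist} constructs the solution. Theorem \ref{thm:stab} gives uniqueness and stability in a class which contains both this solution and those satisfying \eqref{eq:miot}. In the last part of the paper (Proposition \ref{prop:pancake}) we give explicit conditions on smooth data \eqref{eq:cold} under which a pancake forms.

\subsection{Main results}

\subsubsection{Preliminary definitions on Lagrangian solutions and on transversal sheets}

\paragraph{Lagrangian solutions.} We set $K(0)=0$, and write $W_2$ for the quadratic Wasserstein distance between measures of equal mass on $\R^{2d}$.

\begin{definition}[Lagrangian solution]
Let $P$ be a finite positive measure on $C^1([0,T];\R^d)$. Let $f(t)$ and $\rho(t)$ be its images under $x\mapsto(x(t),\dot x(t))$ and $x\mapsto x(t)$. We call $f$ a Lagrangian solution of \eqref{eq:VP} if, for $P$-a.e.\ path $x$ and all $t$,
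\[
\dot x(t)=\dot x(0)+\int_0^t\!\!\int K(x(s)-y)\,\rho(s,dy)\,ds,
\]
the integral being absolutely convergent. It has \emph{logarithmic column density} if there is $A$ such that, for $P$-a.e.\ path,
\begin{equation}\label{eq:column}
\int_0^T\frac{\rho\big(t,B(x(t),r)\big)}{r^d}\,dt\leq A\,|\ln r|\qquad\text{for all }0<r\leq\tfrac12 .
\end{equation}
\end{definition}

Summing \eqref{eq:column} over dyadic shells gives
\begin{equation}\label{eq:short}
\int_0^T\!\!\int_{|x(t)-y|<r}|K(x(t)-y)|\,\rho(t,dy)\,dt\leq CA\,r|\ln r| .
\end{equation}
Hence $Ef$ is a finite measure, and \eqref{eq:VP} holds in the sense of distributions.

\begin{remark}
Under \eqref{eq:miot}, H\"older's inequality with $p=1+|\ln r|$ bounds the integrand in \eqref{eq:column} by $C|\ln r|$ at every time and every point. Condition \eqref{eq:column} asks for this bound only on average along each trajectory.
\end{remark}

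\paragraph{Transversal sheets.} Throughout, $\Omega\subset\R^d$ is a compact convex set of labels, and $\mu\in C^2$ is a probability density supported in its interior.

\begin{definition}[Transversality]
Let $X,V:\Omega\to\R^d$, with $X$ of class $C^1$ and $V$ Lipschitz. For $\kappa>0$, the pair $(X,V)$ is \emph{$\kappa$-transversal} if, for all $a\neq b$ in $\Omega$ and all unit vectors $n$,
\begin{equation}\label{eq:T}
\frac{|X(a)-X(b)|}{|a-b|}+|\nabla X(b)^{\top}n|+\frac{|n\cdot(V(a)-V(b))|}{|a-b|}\geq\kappa .
\end{equation}
\end{definition}

\begin{remark}
If $V\in C^1$, compactness shows that \eqref{eq:T} holds for some $\kappa>0$ exactly when the following is true at each label $b$ with $\det\nabla X(b)=0$. First, $t=0$ is a simple zero of $\det(\nabla X(b)+t\nabla V(b))$. Second, if $X(a)=X(b)$ with $a\neq b$, then $V(a)-V(b)$ is not in the range of $\nabla X(b)$. In words, the collapse is along one axis, and no particle grazes the caustic of another stream. Nothing is assumed on the shape of the caustic.
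\end{remark}

\begin{definition}[Transversal solution]
A transversal solution of mass $m>0$ is a map $X\in C^1([0,T]\times\Omega;\R^d)$ such that:
\begin{itemize}
\item $X(t)$ is bounded in $C^{1,\beta}(\Omega)$ for some $\beta\in(0,1)$, and $V=\partial_tX$ is Lipschitz in $(t,a)$;
\item for some $\kappa>0$, the pair $(X(t),V(t))$ is $\kappa$-transversal for all $t$;
\item for all $(t,a)$, with an absolutely convergent integral,
\begin{equation}\label{eq:newton}
V(t,a)=V(0,a)+m\int_0^t\!\!\int_\Omega K(X(s,a)-X(s,b))\,\mu(b)\,db\,ds .
\end{equation}
\end{itemize}
We use the same name for the Lagrangian solution $f(t)=(X(t),V(t))_\#(m\mu)$.
\end{definition}

\subsubsection{Main results}

Our first theorem gives a time of existence that does not depend on any lower bound for $|\det\nabla X|$.

\begin{theorem}\label{thm:exist}
Let $0<\beta<\alpha<1$ and $\kappa,M>0$. There are $c,C>0$, depending only on these numbers and on $d,\Omega,\mu$, with the following property. Let $X_0,V_0$ have $C^{1,\alpha}(\Omega)$ norms at most $M$, with $X_0$ injective, and let $m,T\in(0,M]$. Assume that
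\[
(X_0+tV_0,V_0)\text{ is $\kappa$-transversal for all }t\in[0,T],\qquad\text{and}\qquad mT\leq c .
\]
Then there is a transversal solution of mass $m$ on $[0,T]$ with initial data $(X_0,V_0)$. It satisfies
\[
\|X(t)\|_{C^{1,\beta}}\leq C,\qquad \|V(t)-V_0\|_{W^{1,\infty}}\leq Cm,\qquad t\in[0,T].
\]
\end{theorem}

The second theorem compares a transversal solution with solutions which need be neither cold nor regular.

\begin{theorem}\label{thm:stab}
Let $f_1$ be a transversal solution on $[0,T]$. Then its force field is bounded and it has logarithmic column density. Let $f_2$ be any Lagrangian solution on $[0,T]$ with the same mass and with logarithmic column density, and set $W=W_2(f_1(0),f_2(0))$.
\begin{itemize}
\item If $W=0$, then $f_1=f_2$.
\item If $0<W\leq1/C$, then for all $t\in[0,T]$
\[
W_2(f_1(t),f_2(t))\leq C\,W^{\exp(-Ct)}\,|\ln W| .
\]
\end{itemize}
The constant $C$ depends only on $f_1$ and on the constant $A$ in \eqref{eq:column} for $f_2$.
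\end{theorem}

\begin{remark}[Arbitrary mass]\label{rem:large}
If $(X_0,V_0)$ is $2\kappa$-transversal, then $(X_0+tV_0,V_0)$ is $\kappa$-transversal for $0\leq t\leq\kappa/(2M)$. So Theorem \ref{thm:exist} gives local existence for any mass, and $\det\nabla X_0$ may already vanish. In particular, consider a smooth one-stream solution on $[0,T_*)$, with $T_*<\infty$. Suppose that $(X,V)(t_k)$ is bounded in $C^{1,\alpha}$ and uniformly transversal along a sequence $t_k\to T_*$. Starting from $t_k$ with $k$ large, the two theorems give a unique continuation beyond $T_*$. By Remark \ref{rem:cross}, a Jacobian that is small and decreasing does go on to change sign.
\end{remark}

\begin{remark}
Some hypothesis on the collapse is needed: a homogeneous gravitating ball released from rest collapses to a point with infinite speed. Our results do not cover collapse along several axes at once, nor the grazing of caustics, and they are local in time. We also do not prove that classical solutions converge to ours as their temperature tends to zero. By Theorem \ref{thm:stab}, this would follow from \eqref{eq:column} with a constant independent of the temperature.
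\end{remark}

Next we apply the theorems to potential flows, the case of interest in cosmology.

\begin{proposition}\label{prop:pancake}
Let $u_0\in C^2(\Omega;\R^d)$ be a gradient. Suppose that the minimum over $\Omega$ of the lowest eigenvalue of $\nabla u_0$ is $-1/t_*<0$. Suppose also that, wherever this minimum is attained, the eigenvalue is simple and $\mu>0$. Then there are $T>t_*$ and $m_0,C>0$ such that, for $0<m\leq m_0$, the datum \eqref{eq:cold} with $\rho_0=m\mu$ has a transversal solution on $[0,T]$, and:
\begin{enumerate}
\item[(i)] the Zel'dovich approximation holds: $\|X(t)-(\mathrm{id}+tu_0)\|_{C^1}\leq Cm$;
\item[(ii)] at time $T$, each point of some non-empty open set is occupied by at least three streams, with positive densities and distinct velocities;
\item[(iii)] $\sup_{t\leq T}\|\rho(t)\|_{L^p}=\infty$ for all $p>3d$.
\end{enumerate}
\end{proposition}

After rescaling time, the proposition applies equally to a fixed density and the velocity $\lambda u_0$ with $\lambda$ large.

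\medskip

Let us describe the method. Seen from a particle $a$, the matter whose labels are at distance about $\ell$ from $a$ is locally either a regular cloud or a stack of regular hypersurfaces. By \eqref{eq:T}, the particle crosses these hypersurfaces with relative speed of order $\ell$. Each dyadic scale $\ell$ then contributes $O(1)$ to the time integral of $|\nabla E|$. The sum over scales costs one logarithm, which can be absorbed.

Several tools are borrowed. Integrating the force along trajectories goes back to Pfaffelmoser \cite{Pf}. Estimates with a decreasing H\"older exponent come from Bahouri and Chemin \cite{BC}. The proof of Theorem \ref{thm:stab} couples characteristics as in \cite{Do,HM}. It uses a weighted form of Loeper's $L^2$ estimate \cite{Lo}, which we obtain from the maximal function inequality used by Crippa and De Lellis \cite{CDL}.

Section \ref{sec:exist} contains the estimates on the field and the proof of Theorem \ref{thm:exist}. Theorem \ref{thm:stab} is proved in Section \ref{sec:stab}, and Proposition \ref{prop:pancake} in Section \ref{sec:pancake}.

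\section{Proof of Theorem \ref{thm:exist}}\label{sec:exist}

After a dilation of the labels we assume that $\operatorname{diam}\Omega\leq1/3$. The H\"older seminorm $[\,\cdot\,]_\sigma$ on $\Omega$ is then nondecreasing in $\sigma$. The exponent $\sigma$ always lies in $[\beta,\alpha]$, and constants are uniform in it.

A \emph{mollifier of radius $\eps$} is a smooth radial probability density $\eta$ vanishing outside $B(0,\eps)$. By Newton's theorem,
\begin{equation}\label{eq:newtonthm}
|K*\eta|\leq|K|,\qquad K*\eta=K\ \text{ outside }B(0,\eps).
\end{equation}
We write $\eta_\eps$ for the rescalings of a fixed mollifier of radius $1$ which is positive on $B(0,1)$.

We denote by $s_1\geq\dots\geq s_d$ the singular values of a matrix. If $(X,V)$ is $\kappa$-transversal, then
\begin{equation}\label{eq:rank}
s_{d-1}(\nabla X)\geq\kappa/2 .
\end{equation}
To see this, let $a$ tend to an interior point $b$ along the last right singular vector of $\nabla X(b)$. Choose $n$ orthogonal to $V(a)-V(b)$ in the span of the last two left singular vectors. Then \eqref{eq:T} gives $s_d+s_{d-1}\geq\kappa$.

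\subsection{An estimate for the Newton kernel on a hypersurface}

The following lemma is classical potential theory. We prove it in order to have uniform constants. We write $x=(x',x_d)$.

\begin{lemma}\label{lem:layer}
Let $g,k:\R^{d-1}\to\R$, with $k$ supported in a ball of radius $B\ell$ and
\[
\|\nabla g\|_\infty+\ell^\sigma[\nabla g]_\sigma+\|k\|_\infty+\ell^\sigma[k]_\sigma\leq B .
\]
Let $\nu$ be the image of $k(y')\,dy'$ under $y'\mapsto(y',g(y'))$. Set $G=K*\nu$ and $\phi(x)=x_d-g(x')$. Then, off the graph of $g$,
\begin{equation}\label{eq:layer}
|G|\leq C,\qquad|\nabla^jG|\leq C\ell^{-\sigma}|\phi|^{\sigma-j}\quad(j=1,2),
\end{equation}
with $C=C(d,\alpha,\beta,B)$. The distributional gradient of $G$ is
\begin{equation}\label{eq:jump}
\nabla G\,dx+\gamma|\mathbb S^{d-1}|\,(n\otimes n)\,\nu ,
\end{equation}
where $\nabla G$ is the pointwise gradient and $n$ is the unit normal to the graph.
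\end{lemma}

\begin{proof}
By scaling, let $\ell=1$. The integral of $\nabla^jK(x-\cdot)$ over a hyperplane not containing $x$ is zero for $j=1,2$. Indeed, tangential derivatives integrate to zero, and normal derivatives reduce to tangential ones because $\nabla K$ is symmetric and traceless away from the origin.

We may therefore subtract from $\nabla^jG(x)$ the same integral with $k$ replaced by $k(x')$ and $g$ replaced by its affine Taylor polynomial at $x'$. The two graphs differ by at most $B|y'-x'|^{1+\sigma}$ above $y'$. The points between them are at distance at least $c(|\phi(x)|+|y'-x'|)$ from $x$. Hence
\[
|\nabla^jG(x)|\leq C\int_{\R^{d-1}}\frac{|y'-x'|^\sigma\,dy'}{(|\phi(x)|+|y'-x'|)^{d-1+j}}\leq C|\phi(x)|^{\sigma-j}.
\]
Clearly $|G|\leq C$ where $|\phi|\geq1$. Integration along vertical lines shows that $G$ is bounded and has a trace on each side of the graph. The singular part of its gradient is thus the jump of $G$, tensored with $n$, times surface measure. It is symmetric and has trace $\operatorname{div}G=\gamma|\mathbb S^{d-1}|\nu$. This gives \eqref{eq:jump}.
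\end{proof}

\subsection{The field of a moving sheet}\label{sec:sheet}

Let $I$ be a compact time interval with $|I|\leq\tau$. Let $X\in C^1(I\times\Omega;\R^d)$ and $V=\partial_tX$. No equation is assumed in this subsection. We write $X_a=X(t,a)$ and $V_a=V(t,a)$. For some $0<\kappa\leq1\leq M\leq N$, we assume on $I$:
\begin{enumerate}
\item[(H1)] $\|\nabla X(t)\|_\infty+[\nabla X(t)]_\sigma\leq M$ and $s_{d-1}(\nabla X)\geq\kappa$.
\item[(H2)] $V$ is $N$-Lipschitz in $t$ and in $a$, and $N\sqrt\tau\leq c_*$.
\item[(H3)] If $|X_a-X_b|\leq\sqrt\tau\,|a-b|$, $|n|=1$ and $|\nabla X(t,b)^\top n|\leq\kappa$, then $|n\cdot(V_a-V_b)|\geq\kappa|a-b|$.
\end{enumerate}
Constants $c,C$ depend only on $d,\Omega,\mu,\alpha,\beta,\kappa,M$, and $c_*$ is a sufficiently small constant of this kind. Constants $C'$ may also depend on $N$ and $\tau$. This distinction is needed to close the estimates.

\paragraph{Patches.} Fix $a\in\Omega$. A \emph{patch} is a ball $Q=B(b_Q,\ell)$ with $b_Q\in\supp\mu$ and $\ell=\ell_Q=c_0|b_Q-a|$. We choose $c_0\leq1/10$, independently of $N$ and $\tau$, so small that $3Q\subset\Omega$ and $M(3c_0)^\beta\leq\kappa/200$. Let $A_Q$ be the value of $\nabla X(\cdot,b_Q)$ at the left end of $I$. Then
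\begin{equation}\label{eq:frozen}
|\nabla X(t,b)-A_Q|\leq\kappa/100,\qquad7\ell\leq|a-b|\leq C\ell\qquad\text{on }I\times3Q.
\end{equation}
The Whitney construction gives a family of patches, with at most $C$ of them in each dyadic range of $\ell$, and functions $0\leq\psi_Q\in C_c^\infty(Q)$ such that
\[
\sum_Q\psi_Q=1\ \text{ on }\supp\mu\setminus\{a\},\qquad|\nabla^j\psi_Q|\leq C\ell^{-j}\quad(j\leq2).
\]

For a continuous weight $w(t,b)$ which vanishes for $b\notin Q$, and a mollifier $\eta$, set
\[
\|w\|_Q=\sup_{t\in I}\big(\|w(t)\|_\infty+\ell^\sigma[w(t)]_\sigma\big),\qquad
G[w](t,x)=\int(K*\eta)(x-X_b)\,w(t,b)\,db .
\]
A $C^1$ curve $x(t)$ is \emph{admissible} for $Q$ if $|x(t)-X_a|+|\dot x(t)-V_a|\leq\tau\ell$ on $I$. Convex combinations of admissible curves are admissible.

\begin{lemma}\label{lem:patch}
Under (H1) alone, and for any mollifier,
\begin{equation}\label{eq:sup}
|G[w]|\leq C\ell\,\|w\|_Q .
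\end{equation}
Under (H1)--(H3), if $\eta$ has radius at most $\tau\ell$ and $x$ is admissible, then
\begin{equation}\label{eq:TV}
\int_I|\nabla G[w](t,x(t))|\,dt\leq C\|w\|_Q .
\end{equation}
\end{lemma}

\begin{proof}
Let $\|w\|_Q=1$. For \eqref{eq:sup} we may take $I$ to be a single time, in which case \eqref{eq:frozen} needs only (H1).

\emph{Regular patches: $s_d(A_Q)\geq\kappa/2$.} By \eqref{eq:frozen}, $X(t)$ is bi-Lipschitz on $3Q$. The density of $X(t)_\#(w\,db)$ is supported in a ball of radius $M\ell$, is bounded by $C$, and has seminorm at most $C\ell^{-\sigma}$. The H\"older estimates for the Newtonian potential \cite[Chapter 4]{GT} give
\begin{equation}\label{eq:schauder}
|G[w]|\leq C\ell,\qquad|\nabla G[w]|\leq C,\qquad[\nabla G[w](t)]_\sigma\leq C\ell^{-\sigma}.
\end{equation}
Both claims follow.

\emph{Singular patches: $s_d(A_Q)<\kappa/2$.} Choose orthonormal coordinates for labels and for positions in which $A_Q=\operatorname{diag}(s_1,\dots,s_d)$. We cut the patch into \emph{leaves} $\{b_d=\lambda\}$, where $\lambda$ ranges over an interval of length $2\ell$.

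Fix $\lambda$. By \eqref{eq:frozen}, the map $\Phi_t:b'\mapsto X'(t,b',\lambda)$ is bi-Lipschitz on the disc $|b'-b_Q'|<2\ell$, with lower constant $0.99\kappa$. Its image contains the $\kappa\ell/2$-neighbourhood of $\Phi_t(\{|b'-b'_Q|\leq\ell\})$. So the image of the leaf is a graph $x_d=g(t,x')$, with $|\nabla g|\leq1/99$. Its unit normal $n=n(t,b)$ is orthogonal to $\partial_1X,\dots,\partial_{d-1}X$, whence
\begin{equation}\label{eq:normal}
|\nabla X(t,b)^\top n|=|n\cdot\partial_dX(t,b)|\leq\kappa .
\end{equation}

Let $\nu_\lambda(t)$ be the image of $w(t,b',\lambda)\,db'$ under $X(t)$, and let $G_\lambda=K*\nu_\lambda$. Then
\[
G[w]=\int\eta*G_\lambda\,d\lambda .
\]
Using a cutoff, extend $g$ to $\R^{d-1}$ without changing it on the $\kappa\ell/4$-neighbourhood of $\Phi_t(\{|b'-b'_Q|\leq\ell\})$. Lemma \ref{lem:layer} then applies to $G_\lambda$ with $B=C$, and \eqref{eq:sup} follows. For \eqref{eq:TV} it suffices to show that each leaf contributes at most $C/\ell$. Below, $|y|\leq\tau\ell$.

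\emph{Far leaves.} Suppose that $|X_a-X_b|>\sqrt\tau\ell/4$ for all $t\in I$ and all $b\in\overline Q$ on the leaf. Then $x(t)-y$ stays at distance at least $\sqrt\tau\ell/8$ from $\supp\nu_\lambda(t)$. Since $|\nu_\lambda|$ gives mass at most $CR^{d-1}$ to balls of radius $R$,
\begin{equation}\label{eq:far}
|\nabla^jG_\lambda(t,x(t)-y)|\leq C(\sqrt\tau\ell)^{-j},\qquad j=1,2 .
\end{equation}
As $|I|\leq\tau$, this leaf contributes at most $C\sqrt\tau/\ell$.

\emph{Near leaves.} Otherwise, there is $b_1\in\overline Q$ on the leaf with $|X_a-X_{b_1}|\leq\sqrt\tau\ell/4$ at some time. By (H2), on all of $I$,
\[
|x(t)-y-X_{b_1}|\leq\tfrac14\sqrt\tau\ell+CN\tau\ell\leq\tfrac12\sqrt\tau\ell .
\]
So $x(t)-y$ stays over the unmodified part of the graph. Its height $\phi(t)$ is given by $x(t)-y=X_b+\phi(t)e_d$, for a point $b=b(t)\in3Q$ of the leaf. Both $|\phi(t)|$ and $|X_a-X_b|$ are at most $\sqrt\tau\ell$. Differentiating $X_d=g(t,X')$ in time, we find
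\[
\dot\phi=(-\nabla g,1)\cdot(\dot x-V_b).
\]
Hence (H3), \eqref{eq:frozen} and \eqref{eq:normal} give
\begin{equation}\label{eq:speed}
|\dot\phi|\geq|n\cdot(\dot x-V_b)|\geq\kappa\ell\qquad\text{on }I .
\end{equation}

In particular, for each $y$ there is at most one \emph{crossing}, that is, one pair $(t,b)$ with $b\in\overline Q$ on the leaf and $x(t)-y=X(t,b)$. The map $(t,b')\mapsto y=x(t)-X(t,b',\lambda)$ has there the Jacobian
\[
\mathcal J=|\det(\partial_1X,\dots,\partial_{d-1}X,\dot x-V_b)|\geq c\ell .
\]
We use \eqref{eq:jump} and make this change of variables in the singular part. For any bounded Borel function $\chi$, this yields
\begin{equation}\label{eq:repr}
\int_I\chi\,\nabla(\eta*G_\lambda)(t,x(t))\,dt=\int\eta(y)\Big\{\int_I\chi\,\nabla G_\lambda(t,x(t)-y)\,dt+\Theta\Big\}\,dy .
\end{equation}
Here $\Theta=0$ if there is no crossing, and otherwise
\begin{equation}\label{eq:Theta}
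\Theta=\gamma|\mathbb S^{d-1}|\,\frac{\chi\,w\;n\otimes n}{\mathcal J}\qquad\text{evaluated at the crossing.}
\end{equation}
If $|\chi|\leq1$, then $|\Theta|\leq C/\ell$. By \eqref{eq:layer} and \eqref{eq:speed}, the inner integral in \eqref{eq:repr} is at most $C\int_I\ell^{-\sigma}|\phi|^{\sigma-1}dt\leq C/\ell$. This proves \eqref{eq:TV}.
\end{proof}

\begin{lemma}\label{lem:column}
Under (H1)--(H3), for all $a\in\Omega$ and $0<r\leq1/2$,
\[
\int_I\int_{\{|X_a-X_b|<r\}}\mu(b)\,db\,dt\leq C'r^d|\ln r| .
\]
\end{lemma}

\begin{proof}
The patches with $\tau\ell<2r$ lie in $B(a,C'r)$ and contribute at most $C'r^d$. There are at most $C|\ln r|$ other patches. For each of them, apply \eqref{eq:TV} with $w=\psi_Q\mu$, $\eta=\eta_{2r}$ and $x=X_a$. The claim follows on taking the trace, because $\operatorname{div}(K*\eta)=\gamma|\mathbb S^{d-1}|\eta$ and $\eta_{2r}\geq cr^{-d}$ on $B(0,r)$.
\end{proof}

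\subsection{A regularized characteristic system}

Let $0\leq\omega\leq1$ be smooth, equal to $0$ on $B(0,1)$ and to $1$ outside $B(0,2)$. Set $\omega_\eps=\omega(\cdot/\eps)$. Given $\eps>0$, the injectivity of $X_0$ allows us to choose $\eps'>0$ with
\begin{equation}\label{eq:epsprime}
\eps'\leq\tau(c_0\eps/2)^2,\qquad \eps'<|X_0(a)-X_0(b)|\ \text{ whenever }|a-b|\geq\eps/2 .
\end{equation}
The number $\tau$ will be fixed in Section \ref{sec:completed}, independently of $\eps$. With $\widetilde K=K*\eta_{\eps'}$, we consider
\begin{equation}\label{eq:approx}
\partial_t^2X=F,\qquad F(t,a)=m\int\widetilde K(X_a-X_b)\,\omega_\eps(a-b)\,\mu(b)\,db,
\end{equation}
with initial data $(X_0,V_0)$ and $m\leq M$. This is a globally Lipschitz differential equation in $C(\Omega)$, so it has a global solution. Each trajectory then solves an ordinary differential equation which is smooth in the position and in the parameter $a$. Hence $t\mapsto(X(t),V(t))$ is continuous in $C^{1,\alpha}(\Omega)$.

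Let $e$ be a unit vector and $\xi=\partial_eX$. Translating $a$ and $b$ together, we get $\partial_eF=m(\mathcal T+\mathcal R)$, where
\begin{equation}\label{eq:TR}
\begin{split}
\mathcal T(t,a)&=\int\nabla\widetilde K(X_a-X_b)\,(\xi_a-\xi_b)\,\omega_\eps(a-b)\,\mu(b)\,db,\\
\mathcal R(t,a)&=\int\widetilde K(X_a-X_b)\,\omega_\eps(a-b)\,\partial_e\mu(b)\,db .
\end{split}
\end{equation}
We split these integrals into patches. On a patch, $|\nabla^j\omega_\eps(a-\cdot)|\leq C\ell^{-j}$ for $j\leq 2$. Every patch that contributes has $\ell\geq c_0\eps/2$, so that
\begin{equation}\label{eq:smallshift}
\eps'\leq\tau\ell^2,
\end{equation}
and Lemma \ref{lem:patch} applies.

The next lemma bounds $\nabla V$. It also shows that $\partial_eV$ varies little when $e$ is a direction of collapse. Let $\Psi(\zeta)=\zeta(1+|\ln\zeta|)$ for $\zeta\leq1$, and $\Psi(\zeta)=1$ for $\zeta\geq1$. This function is concave and nondecreasing.

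\begin{lemma}\label{lem:lip}
Let $X$ solve \eqref{eq:approx}. There is a constant $C_1$, independent of $N,\tau,\eps$, such that $|F|\leq C_1m$ whenever (H1) holds. If (H1)--(H3) hold on $I$, then
\begin{equation}\label{eq:kick}
\int_I|\partial_eF(t,a)|\,dt\leq C_1m\,\Psi\Big(|I|+\sup_I|\partial_eX(\cdot,a)|\Big)\leq C_1m .
\end{equation}
If moreover $N|I|\leq\zeta$, and $|X_a-X_b|\leq\zeta|a-b|$ at some time in $I$, then
\begin{equation}\label{eq:relvel}
\osc_I\,(V_a-V_b)\leq Cm\min\big\{|I|,\ |a-b|\,\Psi(\zeta+|a-b|^\sigma)\big\}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:sup}, $m^{-1}|F|+|\mathcal R|\leq C\sum_Q\ell_Q\leq C$.

Let $w_Q=\psi_Q\,\omega_\eps(a-\cdot)\,\mu$, and let $\mathcal T_Q$ be the corresponding part of $\mathcal T$. Since $\|(\xi_a-\xi)w_Q\|_Q\leq C\ell^\sigma$, estimate \eqref{eq:TV} gives $\int_I|\mathcal T_Q|\,dt\leq C\ell^\sigma$. On the other hand, integration by parts in $b$ gives
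\[
\mathcal T_Q=\nabla G[w_Q](t,X_a)\,\xi_a-G[\partial_ew_Q](t,X_a).
\]
As $\|\partial_ew_Q\|_Q\leq C/\ell$, Lemma \ref{lem:patch} also gives $\int_I|\mathcal T_Q|\,dt\leq C\zeta_0$, with $\zeta_0=|I|+\sup_I|\xi_a|$. Now \eqref{eq:kick} follows from $\sum_Q\min\{\ell_Q^\sigma,\zeta_0\}\leq C\Psi(\zeta_0)$.

The first bound in \eqref{eq:relvel} comes from $|F|\leq C_1m$. For the second, take $e=(a-b)/|a-b|$. At some time, the mean of $\partial_eX$ over the segment $[b,a]$ has norm at most $\zeta$. By (H1) and (H2), $|\partial_eX|\leq2\zeta+M|a-b|^\sigma$ on $I\times[b,a]$. It remains to integrate \eqref{eq:kick} over the segment.
\end{proof}

We come to the main estimate. The function $\partial_eF$ concentrates at crossing times which depend on $a$, so we estimate its modulus of continuity after testing in time.

\begin{lemma}\label{lem:holder}
Let $X$ solve \eqref{eq:approx} and satisfy (H1)--(H3) on $I\subset[0,\infty)$. Let $\chi$ be Lipschitz on $I$, with $|\chi|\leq h$ and $|\chi'|\leq1$. Assume that $\chi$ vanishes at each endpoint of $I$ other than $t=0$. Then, for $a\neq\bar a$ in $\Omega$, with $r=|a-\bar a|$ and $L=|\ln r|$,
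\[
\Big|\int_I\chi(t)\,\big(\partial_eF(t,\bar a)-\partial_eF(t,a)\big)\,dt\Big|\leq C'm\,r^\sigma\big(hL+h^{1-\sigma}\big).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to one patch.} Let $R=4Nr/(c_0\tau)$. In the integrals \eqref{eq:TR}, for both $a$ and $\bar a$, insert
\[
1=(1-\omega_R(b-a))+\omega_R(b-a).
\]
We estimate the inner parts separately, using the patches of $a$ and of $\bar a$ respectively. Only patches with $\ell\leq CR$ occur. As in Lemma \ref{lem:lip}, each contributes at most $Ch\ell^\sigma$, so the total is at most $C'hr^\sigma$.

For the outer parts we use the patches of $a$ for both labels. At most $CL$ patches occur, and they satisfy $2Nr\leq\tau\ell$. Thus the curves $X(\cdot,a_\theta)$, where $a_\theta=a+\theta(\bar a-a)$ and $\theta\in[0,1]$, are admissible. A patch that contributes has $(1+2c_0)|b_Q-a|\geq\eps$. Hence \eqref{eq:smallshift} holds, and
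\begin{equation}\label{eq:apart}
|a_\theta-b|\geq(1-2c_0)|b_Q-a|\geq\eps/2\qquad\text{for }b\in\overline Q .
\end{equation}

Fix such a patch. When $a$ is replaced by $\bar a$, the weight in $\mathcal R$ changes by at most $Cr/\ell$ in the norm $\|\cdot\|_Q$, and the point $X_a$ moves by at most $Mr$. By \eqref{eq:sup}, and by \eqref{eq:TV} along the convex combinations of $X_a$ and $X_{\bar a}$, the term $\mathcal R$ contributes at most $Chr$. The weight in $\mathcal T$ changes by at most $C(r^\sigma+\ell^\sigma r/\ell)\leq Cr^\sigma$. By \eqref{eq:TV}, this contributes at most $Chr^\sigma$. It remains to estimate
\[
\Delta_Q=\int_I\chi\,\big(\nabla G[w](t,X_{\bar a})-\nabla G[w](t,X_a)\big)\,dt,
\]
where $w$ is a component of $(\xi_a-\xi_b)\,\psi_Q(b)\,\omega_R(b-a)\,\omega_\eps(a-b)\,\mu(b)$. Note that
\begin{equation}\label{eq:w}
|w|\leq C\ell^\sigma,\qquad[w(t)]_\sigma\leq C,\qquad w\text{ is $C'$-Lipschitz in }t .
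\end{equation}
We claim that
\begin{equation}\label{eq:claim}
|\Delta_Q|\leq C'\Big(hr^\sigma+\ell^\sigma\min\{h,r\ell^{\sigma-1}\}+h\min\{r\ell^{2\sigma-2},\ell^{2\sigma}L\}\Big).
\end{equation}
This implies the lemma. Indeed, the first term sums to at most $Chr^\sigma L$. The second is at most $h^{1-\sigma}r^\sigma\ell^{\sigma^2}$, which is summable over the patches. The third sums to at most $Chr^\sigma L$, as one sees by separating $\ell\geq\sqrt r$ from $\ell<\sqrt r$.

For a regular patch, \eqref{eq:claim} follows from \eqref{eq:schauder}. For a singular patch, we show that each leaf contributes at most $\ell^{-1}$ times the right-hand side of \eqref{eq:claim}. By \eqref{eq:far}, a far leaf contributes at most $C'hr\ell^{\sigma-2}\leq C'hr^\sigma/\ell$. For a near leaf we use \eqref{eq:repr}, and fix $|y|\leq\eps'$.

\medskip

\emph{Step 2: the pointwise gradient.} Let $\phi$ and $\bar\phi$ be the heights of $X_a-y$ and $X_{\bar a}-y$, so that $|\phi-\bar\phi|\leq2Mr$. We apply \eqref{eq:layer} with $j=2$ where $|\phi|\geq4Mr$, and with $j=1$ elsewhere. Since both heights satisfy \eqref{eq:speed},
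\begin{align*}
\int_I|\nabla G_\lambda(t,X_{\bar a}-y)-\nabla G_\lambda(t,X_a-y)|\,dt
&\leq\frac C\ell\Big(\int_{4Mr}^\infty r\,z^{\sigma-2}\,dz+\int_0^{6Mr}z^{\sigma-1}\,dz\Big)\\
&\leq Cr^\sigma/\ell .
\end{align*}

\emph{Step 3: the motion of the crossing.} Let $\Theta(\theta)$ be the quantity \eqref{eq:Theta} for the curve $X(\cdot,a_\theta)$. Let $\mathcal O$ be the set of $\theta\in[0,1]$ for which there is a crossing $(t(\theta),b(\theta))$ with $t(\theta)$ in the interior of $I$ and $b(\theta)\in Q$. By the implicit function theorem, $\mathcal O$ is open in $[0,1]$ and the crossing is a $C^1$ function of $\theta\in\mathcal O$. Differentiating $X(t,a_\theta)-X(t,b)=y$, we obtain
\begin{equation}\label{eq:ift}
\nabla X(t,a_\theta)(\bar a-a)+\frac{dt}{d\theta}\,(V_{a_\theta}-V_b)-\nabla_{b'}X(t,b)\,\frac{db'}{d\theta}=0 .
\end{equation}

At a crossing, \eqref{eq:normal} improves to
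\begin{equation}\label{eq:flat}
|\nabla X(t,a_\theta)^\top n|\leq C\ell^\sigma .
\end{equation}
To prove this, let $u=(a_\theta-b)/|a_\theta-b|$. Since $|X_{a_\theta}-X_b|=|y|\leq\ell^2$, (H1) gives $|\nabla X(t,b)u|\leq C\ell^\sigma$. If $|u_d|\geq1/2$, then $|n\cdot\partial_dX(t,b)|\leq C\ell^\sigma$, and \eqref{eq:flat} follows from \eqref{eq:normal} and (H1). If $|u_d|<1/2$, then $|\nabla X(t,b)u|\geq\kappa/4$ by \eqref{eq:frozen}. In that case $\ell^\sigma\geq c$, and \eqref{eq:flat} is trivial.

We take the scalar product of \eqref{eq:ift} with $n$ and use \eqref{eq:speed} and \eqref{eq:flat}. We then return to \eqref{eq:ift}. This gives
\begin{equation}\label{eq:shift}
\Big|\frac{dt}{d\theta}\Big|\leq Cr\ell^{\sigma-1}\leq Cr^\sigma,\qquad\Big|\frac{db}{d\theta}\Big|\leq C'r .
\end{equation}
So the crossing extends continuously to the closure of each component of $\mathcal O$. By \eqref{eq:epsprime} and \eqref{eq:apart}, there is no crossing at time $0$. Consequently $\chi w=0$ at any crossing with $\theta\notin\mathcal O$, and $\Theta$ vanishes outside $\mathcal O$. It follows that $|\Theta(1)-\Theta(0)|$ is at most twice the supremum of the oscillations of $\Theta$ on the components of $\mathcal O$.

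\medskip

\emph{Step 4: the oscillation of $\Theta$.} Consider one component. By \eqref{eq:shift}, \eqref{eq:w}, (H1) and (H2), the values of $w$, $\nabla X$ and $n$ at the crossing oscillate by at most $C'r^\sigma$. The value of $\chi$ oscillates by at most $C\min\{h,r\ell^{\sigma-1}\}$.

For the relative velocity, fix $\theta_0$ in the component. Replacing the labels $(a_\theta,b(\theta))$ by $(a_{\theta_0},b(\theta_0))$ changes $V_{a_\theta}-V_b$ by at most $C'r$. The crossing times fill an interval of length at most $Cr\ell^{\sigma-1}\leq C\ell^\sigma$. We apply \eqref{eq:relvel} on this interval to the labels $(a_{\theta_0},b(\theta_0))$, with $\zeta=C'\ell^\sigma$. Thus $V_{a_\theta}-V_b$ oscillates by at most
\[
C'\big(r+\min\{r\ell^{\sigma-1},\ell^{1+\sigma}L\}\big).
\]
Recall that $\mathcal J\geq c\ell$, $|V_{a_\theta}-V_b|\leq C'\ell$ and $|w|\leq C\ell^\sigma$. Collecting the terms, we get
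\[
\ell\,\osc\Theta\leq C'\Big(hr^\sigma+\ell^\sigma\min\{h,r\ell^{\sigma-1}\}+h\ell^{\sigma-1}\big(r+\min\{r\ell^{\sigma-1},\ell^{1+\sigma}L\}\big)\Big).
\]
Together with Step 2, this proves \eqref{eq:claim}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:exist} completed}\label{sec:completed}

Let $X^0=X_0+tV_0$. Renaming the constants, we assume that $\kappa\leq1$, that $(X^0(t),V_0)$ is $8\kappa$-transversal on $[0,T]$, and that
\[
\|\nabla X^0(t)\|_\infty+[\nabla X^0(t)]_\alpha\leq M-2,\qquad \|\nabla V_0\|_\infty,\ m,\ T\leq M .
\]
With $C_1$ from Lemma \ref{lem:lip}, set $N=2M(1+2C_1)$. We will choose $\tau$ small, with $N\sqrt\tau\leq c_*$ and $\sqrt\tau\leq\kappa$, and after that we take $mT$ small. Finally, set
\[
\alpha(t)=\alpha-\Lambda t,\qquad\Lambda=(\alpha-\beta)/T .
\]

\paragraph{Uniform bounds.} Let $X$ solve \eqref{eq:approx}. Suppose that on an initial subinterval of $[0,T]$:
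\begin{enumerate}
\item[(B1)] $\|\nabla V(t)\|_\infty\leq N$ and $\|\nabla X(t)-\nabla X^0(t)\|_\infty\leq\kappa$;
\item[(B2)] $|(V_a-V_b)-(V_0(a)-V_0(b))|\leq\kappa|a-b|$ whenever $|X_a-X_b|\leq\sqrt\tau|a-b|$;
\item[(B3)] $[\nabla X(t)-\nabla X^0(t)]_{\alpha(t)}\leq1$.
\end{enumerate}
Then (H1)--(H3) hold on every compact subinterval $I$ with $|I|\leq\tau$, for $\sigma=\alpha(\max I)$. Indeed, (H1) follows from (B1), (B3) and \eqref{eq:rank} for $X^0$. Next, (H2) follows from (B1) and $|F|\leq C_1m$. In the situation of (H3), the first two terms of \eqref{eq:T} for $X^0$ are each at most $2\kappa$. The third is therefore at least $4\kappa$, and (B2) gives the conclusion.

We now improve each of the three bounds. By \eqref{eq:kick},
\begin{equation}\label{eq:gradV}
\|\nabla V(t)-\nabla V_0\|_\infty\leq C_1m(1+T/\tau).
\end{equation}
If $mT$ is small, this gives (B1) with $N/2$ and $\kappa/2$.

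Next we prove (B2) with $\kappa/2$, for all pairs with $|X_a-X_b|\leq2\sqrt\tau|a-b|$. If $T\geq\tau$, this follows from \eqref{eq:gradV}, whose right-hand side is then at most $2C_1mT/\tau$. If $T<\tau$, we apply \eqref{eq:relvel} on $[0,t]$ with $\zeta=2\sqrt\tau$. We use its first bound when $|a-b|\geq\sqrt\tau$ and its second bound otherwise. The left-hand side of (B2) is then at most
\[
CM\big(\sqrt\tau+\Psi(3\tau^{\beta/2})\big)|a-b| .
\]
Since $C$ does not depend on $\tau$, we can fix $\tau$ so that this is at most $\kappa|a-b|/2$.

For (B3) we use the second integration in time:
\[
\partial_eX(t,a)-\partial_eX^0(t,a)=\int_0^t(t-s)\,\partial_eF(s,a)\,ds .
\]
By a partition of unity, the function $s\mapsto t-s$ on $[0,t]$ is a sum of functions $\chi$, at most $C'$ for each dyadic $h\leq2t$, with the following properties. Each $\chi$ is supported in an interval $I\subset[0,t-h/2]$ with $|I|\leq\tau$, vanishes at the endpoints of $I$ other than $0$, and satisfies $|\chi|\leq C'h$ and $|\chi'|\leq C'$. We apply Lemma \ref{lem:holder} with $\sigma=\alpha(t-h/2)$, so that $r^\sigma=r^{\alpha(t)}\exp(-\Lambda hL/2)$. Summing over $h$, we obtain
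\begin{align*}
[\nabla X(t)-\nabla X^0(t)]_{\alpha(t)}
&\leq C'm\,\sup_{L\geq1}\sum_h\Big(hL\exp(-\Lambda hL/2)+h^{1-\alpha}\Big)\\
&\leq C'm\big(\Lambda^{-1}+T^{1-\alpha}\big)\leq C'(mT)^{1-\alpha}.
\end{align*}
This is at most $1/2$ if $mT$ is small.

The improved bounds are true at $t=0$. Moreover $(X,V)$ is continuous in $C^{1,\alpha}$, and $\alpha(t)$ decreases. A continuity argument shows that (B1)--(B3) hold on $[0,T]$, for every $\eps$.

\paragraph{Passage to the limit.} Write $X^\eps$ for the solution of \eqref{eq:approx}. It is bounded in $L^\infty_tC^{1,\beta}$, and $V^\eps$ is uniformly Lipschitz. By (H3), $(X^\eps(t),V^\eps(t))$ is $\sqrt\tau$-transversal. Along a subsequence, $X^\eps\to X$ in $C^1([0,T]\times\Omega)$, and all these properties pass to the limit. The bound on $V-V_0$ follows from \eqref{eq:gradV} and $|F|\leq C_1m$.

It remains to check \eqref{eq:newton}. Fix $a\in\Omega$ and a small $r>0$. On the set $\{(s,b):|X_a-X_b|\geq r\}$ we pass to the limit in the time integral of \eqref{eq:approx} by dominated convergence. On its complement, $|X^\eps_a-X^\eps_b|<2r$ for small $\eps$. Lemma \ref{lem:column} holds for $X^\eps$, hence for $X$ by Fatou's lemma. As in \eqref{eq:short}, and by \eqref{eq:newtonthm}, the complement contributes at most $C'r|\ln r|$ in absolute value, both for $X^\eps$ and for $X$. Letting $r\to0$ completes the proof. \qed

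\begin{remark}\label{rem:cross}
Let $J=\det\nabla X^\eps(t,b)$ at an interior label $b$, and let $e,n$ be the last right and left singular vectors. Letting $a\to b$ in \eqref{eq:T} gives $2s_d+|n\cdot\partial_eV^\eps|\geq\sqrt\tau$. Also $\partial_tJ=\pm s_1\cdots s_{d-1}\,n\cdot\partial_eV^\eps+O(Ns_d)$. Hence $|\partial_tJ|\geq1/C'$ wherever $|J|\leq1/C'$, uniformly in $\eps$. So if the Jacobian of the solution is initially small, nonnegative and decreasing, it crosses zero at a linear rate, whatever the mass.
\end{remark}

\section{Proof of Theorem \ref{thm:stab}}\label{sec:stab}

Let $X$ be the map defining $f_1$, and suppose that it is $3\kappa$-transversal with $\kappa\leq1$. By \eqref{eq:T} and \eqref{eq:rank}, it satisfies (H1)--(H3) on every interval of length $\tau$, if $\tau$ is small. Summing \eqref{eq:sup} over the patches shows that the mollifications of $E_1$ are uniformly bounded, so $E_1\in L^\infty$. Lemma \ref{lem:column} gives \eqref{eq:column}. In the rest of this section, constants may depend on $f_1$ and $A$.

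We lift an optimal coupling of $f_1(0)$ and $f_2(0)$ to a measure $\pi$ on pairs $(a,x_2)$, where $a$ is a label of $f_1$ and $x_2$ is a path of $f_2$. With $x_1=X(\cdot,a)$, set
\[
\delta_0(t)=\sup_{s\leq t}|x_1-x_2|,\qquad\delta(t)=\sup_{s\leq t}\big(|x_1-x_2|+|\dot x_1-\dot x_2|\big),\qquad D(t)=\|\delta(t)\|_{L^2(\pi)} .
\]
Then $D(0)\leq2W$, and $D$ is bounded by \eqref{eq:short}.

Let $0<\eps\leq1/4$ and $L=|\ln\eps|$, and define $E_j^\eps=K*\eta_\eps*\eta_\eps*\rho_j$. By \eqref{eq:newtonthm} and \eqref{eq:short},
\begin{equation}\label{eq:delta}
\delta(t)\leq\delta(0)+\delta_0(t)+I_1(t)+I_2(t)+C\eps L,
\end{equation}
where
\[
I_1(t)=\int_0^t|E_1^\eps(s,x_2)-E_1^\eps(s,x_1)|\,ds,\qquad I_2(t)=\int_0^t|E_2^\eps-E_1^\eps|(s,x_2)\,ds .
\]

\begin{lemma}\label{lem:I1}
We have $\displaystyle I_1(t)\leq CL\,\delta_0(t)+C\int_0^t(\eps+\delta(s))\,ds$.
\end{lemma}

\begin{proof}
Write $E_1^\eps=m\sum_QG[\psi_Q\mu]$, using the patches of $a$ and the mollifier $\eta_\eps*\eta_\eps$. For each patch, the times $s\leq t$ with $2\eps+\delta(s)\leq\tau\ell_Q$ form an initial interval, which is empty except for at most $CL$ patches. On this interval the convex combinations of $x_1$ and $x_2$ are admissible. By \eqref{eq:TV}, the patch contributes there at most $C\delta_0(t)$. At the other times we use \eqref{eq:sup}. At time $s$, the radii of the patches concerned sum to at most $C(\eps+\delta(s))$.
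\end{proof}

\begin{lemma}\label{lem:I2}
We have $\|I_2(t)\|_{L^2(\pi)}\leq CL\,\|\delta_0(t)\|_{L^2(\pi)}$.
\end{lemma}

\begin{proof}
Let $q_j(s,x)=\eps^{-d}\rho_j(s,B(x,2\eps))$. By \eqref{eq:column},
\begin{equation}\label{eq:q}
\int_0^Tq_j(s,x_j(s))\,ds\leq CL\qquad\pi\text{-a.e.}
\end{equation}
If $|x-y|<\eps$, then $q_j(x)\geq\eps^{-d}\rho_j(B(y,\eps))$. Hence, by Jensen's inequality, at each time and for every $g\in L^2(\R^d)$,
\begin{equation}\label{eq:weighted}
\int\frac{|\eta_\eps*g|^2}{q_j}\,d\rho_j\leq\int|g(y)|^2\int\frac{\eta_\eps(x-y)}{q_j(x)}\,\rho_j(dx)\,dy\leq C\|g\|_{L^2}^2 .
\end{equation}

Set $H=K*\eta_\eps*(\rho_2-\rho_1)$. Given $\varphi\in C_c^\infty(\R^d;\R^d)$, let $u=\sum_iK_i*\varphi_i$. Let $g$ be the Hardy-Littlewood maximal function of $|\nabla u|$. Then $\|g\|_{L^2}\leq C\|\varphi\|_{L^2}$, and (see e.g.\ \cite{CDL})
\[
|u(x)-u(y)|\leq C|x-y|\,(g(x)+g(y))\qquad\text{for all }x,y .
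\]
Since $K$ is odd, it follows that
\begin{align*}
\Big|\int H\cdot\varphi\,dx\Big|&=\Big|\int\big(\eta_\eps*u(x_2)-\eta_\eps*u(x_1)\big)\,d\pi\Big|\\
&\leq C\int|x_1-x_2|\,\big(\eta_\eps*g(x_1)+\eta_\eps*g(x_2)\big)\,d\pi .
\end{align*}
The Cauchy-Schwarz inequality, \eqref{eq:weighted} and duality give
\[
\|H(s)\|_{L^2}^2\leq C\int|x_1-x_2|^2\,\big(q_1(s,x_1)+q_2(s,x_2)\big)\,d\pi .
\]
By \eqref{eq:q}, we deduce that $\int_0^t\|H\|_{L^2}^2\,ds\leq CL\|\delta_0(t)\|^2_{L^2(\pi)}$.

Finally, $E_2^\eps-E_1^\eps=\eta_\eps*H$. We apply the Cauchy-Schwarz inequality in time, then \eqref{eq:q} and \eqref{eq:weighted}:
\[
\int I_2(t)^2\,d\pi\leq CL\int_0^t\!\!\int\frac{|\eta_\eps*H|^2}{q_2}\,d\rho_2\,ds\leq CL\int_0^t\|H\|^2_{L^2}\,ds .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Fix $W'>0$ with $W'\geq W$, and let $U(t)=2W'+\int_0^tD(s)\,ds$. By Minkowski's inequality, $\|\delta_0(t)\|_{L^2(\pi)}\leq U(t)$. Hence \eqref{eq:delta} and Lemmas \ref{lem:I1} and \ref{lem:I2} give
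\[
U'(t)=D(t)\leq C|\ln\eps|\,(U(t)+\eps)\qquad\text{for all }0<\eps\leq1/4 .
\]
As long as $U\leq1/4$ we may take $\eps=U(t)$, which gives $U'\leq CU|\ln U|$. Therefore
\[
U(t)\leq(2W')^{\exp(-Ct)} .
\]
If $W'$ is small, this keeps $U$ below $1/4$ on $[0,T]$. Since $W_2(f_1(t),f_2(t))\leq D(t)\leq CU(t)|\ln U(t)|$, the stability estimate follows by taking $W'=W$. If $W=0$, we let $W'\to0$.
\end{proof}

\section{Proof of Proposition \ref{prop:pancake}}\label{sec:pancake}

Let $X^0(t,a)=a+tu_0(a)$, and let $\mathcal Z$ be the set where the minimum $-1/t_*$ is attained. For $0\leq t\leq t_*$ the matrix $\nabla X^0(t,a)$ is symmetric and nonnegative. It is singular only when $t=t_*$ and $a\in\mathcal Z$, and its kernel is then a line.

\begin{lemma}\label{lem:free}
There are $\kappa>0$ and $T>t_*$ such that $(X^0(t),u_0)$ is $\kappa$-transversal for all $t\in[0,T]$.
\end{lemma}

\begin{proof}
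The left-hand side of \eqref{eq:T} is uniformly Lipschitz in $t$, so it suffices to consider $[0,t_*]$. Suppose that it tends to zero along a sequence $(t_k,a_k,b_k,n_k)$. We may assume that this sequence converges to $(t,a,b,n)$, and that $(a_k-b_k)/|a_k-b_k|\to e$.

The second term of \eqref{eq:T} shows that $t=t_*$ and that $n$ spans the kernel of $\nabla X^0(t_*,b)$. The first term gives
\[
\int_0^1\nabla X^0\big(t_*,b+\theta(a-b)\big)\,e\,d\theta=0 .
\]
These matrices are nonnegative and continuous in $\theta$, so $\nabla X^0(t_*,b)e=0$, and $e=\pm n$. But
\[
t_k\big(u_0(a_k)-u_0(b_k)\big)=X^0(t_k,a_k)-X^0(t_k,b_k)-(a_k-b_k).
\]
So the third term of \eqref{eq:T} tends to $1/t_*$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pancake}]
By Lemma \ref{lem:free}, Theorem \ref{thm:exist} applies for small $m$, with $\alpha=3/4$ and $\beta=1/2$. This gives the solution and (i).

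Fix $a_*\in\mathcal Z$ and set $x_*=X^0(t_*,a_*)$. By the argument of Lemma \ref{lem:free}, every preimage of $x_*$ under $X^0(t_*)$ lies in $\mathcal Z$, hence in the open set $\mathcal U=\{\mu>0\}$. Therefore all maps uniformly close to $X^0(t_*)$ have the same Brouwer degree on $\mathcal U$ at all points close to $x_*$. This degree is $1$, because $X^0(t)$ is injective with positive Jacobian for $t<t_*$.

Take $T$ close to $t_*$, and then $m$ small. By (i), $X(T)$ has degree $1$ near $X(T,a_*)$, and $\det\nabla X(T,a_*)<0$. By Sard's theorem there is a regular value near $X(T,a_*)$ which has a preimage of negative Jacobian. It must then have at least two preimages of positive Jacobian in $\mathcal U$. By the inverse function theorem, the three preimages persist on a neighbourhood of this value. Their velocities are distinct, since $X(T)-TV(T)$ is within $Cm$ of the identity in Lipschitz norm, hence injective. This proves (ii).

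At some time $t\in(0,T)$ the matrix $\nabla X(t,a_*)$ has a unit vector $e$ in its kernel. Consider the cylinder centred at $a_*$ with radius $r$ and with length $r^{2/3}$ in the direction $e$. Since $X(t)\in C^{1,1/2}$, it is mapped into a ball of radius $Cr$. For small $r$ this ball has mass at least $cm\,r^{d-1/3}$. If $\rho(t)$ were in $L^p$, its mass would be at most $Cr^{d-d/p}$. Hence $p\leq3d$, which proves (iii).
\end{proof}

\end{document}
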